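# Periodic and steady Boltzmann flows between plates, arbitrarily far from equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hard-sphere gas is confined between two diffusely reflecting plates whose positions, tangential velocities and temperatures are periodic in time. We prove that the Boltzmann equation has a positive periodic solution of any prescribed mass, bounded by a Gaussian. No restriction is placed on the amplitude, frequency, wall speed, temperature ratio or Knudsen number. For constant data we obtain bounded solutions of the steady plane heat-transfer and Couette problems for all parameter values.

## 1. The problem and the result

Let $a<b$ be $T$-periodic $C^2$ functions, and let $\Omega=\{(t,x):a(t)<x<b(t)\}$. Each wall $X\in\{a,b\}$ has a temperature $\theta_X(t)>0$ and a velocity $U_X(t)\in\mathbb R^3$ with first component $\dot X(t)$. Both are continuous and $T$-periodic. We study

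$$\mathcal TF:=\partial_tF+v_1\partial_xF=Q(F):=Q^+(F)-\nu[F]F\quad\text{in }\Omega\times\mathbb R^3,\tag{1.1}$$

$$Q^+(F)=\iint|g|F'F'_*\,d\sigma\,dv_*,\qquad \nu[F]=\int|g|F_*\,dv_*.$$

Here $g=v-v_*$, the velocities $v',v_*'$ are $(v+v_*\pm|g|\sigma)/2$, and $d\sigma$ is the uniform probability on $\mathbb S^2$. A factor $1/\mathrm{Kn}$ in front of $Q$ is removed by multiplying $F$ by a constant. Arbitrary mass therefore covers arbitrary Knudsen number.

A velocity is *incoming* if $v_1>\dot a$ at $a$, or $v_1<\dot b$ at $b$. It is *outgoing* if the reverse inequality holds. Put $d\Gamma=|v_1-\dot X|\,dv$. Diffuse reflection means that, for incoming $v$,

$$F=j_X[F]\,M_X,\qquad j_X[F]=\int_{\rm out}F\,d\Gamma,\qquad M_X=\frac{e^{-|v-U_X|^2/2\theta_X}}{2\pi\theta_X^2}.\tag{1.2}$$

The measure $M_X\,d\Gamma$ is a probability on each of the two half-spaces.

For $(t,x)\in\overline\Omega$, let $\bar s\in[0,\infty]$ be the supremum of the $s\ge0$ such that $(t-r,x-rv_1)\in\Omega$ for $0<r<s$. If $\bar s<\infty$, let $Y$ be the wall reached at time $t-\bar s$. The equation $\mathcal TF+\nu F=q$ with inflow $j_XM_X$ has the mild form

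$$F(t,x,v)=e^{-\Lambda(\bar s)}(j_YM_Y)(t-\bar s,v)+\int_0^{\bar s}e^{-\Lambda(s)}q(t-s,x-sv_1,v)\,ds,\tag{1.3}$$

where $\Lambda(s)=\int_0^s\nu(t-r,x-rv_1,v)\,dr$. The first term is omitted if $\bar s=\infty$, which requires $v_1=0$.

**Definition.** A *periodic solution* is a $T$-periodic function $F\ge0$ in $C(\overline\Omega;L^1(\mathbb R^3))$, bounded by some Gaussian in $v$, that satisfies (1.3) everywhere with $(\nu,q,j)=(\nu[F],Q^+(F),j[F])$.

Such an $F$ solves (1.1) along every characteristic and in distributions, without renormalization. Its mass $\iint F\,dv\,dx$ is constant in time.

**Theorem.** *Let the wall data be as above and let $m>0$.*

1. *There is a periodic solution of mass $m$.*
2. *There are $C,c,\alpha>0$, depending only on the wall data and $m$, such that every periodic solution of mass $m$ satisfies*
$$0<F\le Ce^{-\alpha|v|^2},\qquad \int F\,dv\ge c,\qquad j_a,j_b\ge c.$$
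3. *If the wall data do not depend on time, there is a time-independent solution of mass $m$.*

We claim neither uniqueness nor stability, and the constants are not uniform in the Knudsen number.

### Previous results

Aoki, Kosuge, Fujiwara and Goudon [1] observed periodic states driven by an oscillating plate numerically. Duan and Zhang [10] studied their existence when $a=0$, the temperatures are equal, and $\|b-1\|_{C^2}$ is small. The other periodic results known to me are also perturbative. They include periodic wall temperatures [9] and periodic forces in $\mathbb R^3$ [8]. The free piston has likewise been treated near equilibrium [6].

For steady flows, bounded solutions are known for small temperature variations [11], and for small shear combined with small temperature variations (see [7] and its references). For large data, Arkeryd and Nouri [2] constructed weak $L^1$ solutions in a slab, normalized by a velocity-weighted mass. Their theory gives no pointwise upper bound.

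For the Cauchy problem on the line or circle, Zhu [14] recently proved large-data global well-posedness for hard spheres, following [3, 4, 5]. His bound has the form $M_0e^{C(1+t)}$, where $C$ depends on the initial relative entropy. It does not apply to a driven periodic state, which has no initial datum and no given bound on its energy or entropy.

To my knowledge, part 1 is the first existence theorem for a periodically driven Boltzmann equation far from equilibrium, in any solution class. Part 3 appears to give the first bounded solutions of the two classical steady problems for arbitrary data.

### Plan

The main work is part 2. We must exclude unlimited heating, collapse to a cold gas that hardly touches the walls, and concentration.

Section 3 excludes heating with a virial functional weighted exponentially in the mass coordinate. Section 4 converts the wall pressure into damping along every characteristic, and combines this with logarithmic test functions to exclude the other two scenarios. Section 5 derives pointwise bounds. Section 6 obtains existence by a degree argument.

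## 2. Preliminaries

Constants $C,c>0$ depend only on $T$, $m$, and upper bounds for $\|a\|_{C^2}$, $\|b\|_{C^2}$, $(b-a)^{-1}$, $|U_X|$ and $\theta_X^{\pm1}$. Every $o(1)$ is uniform in the same sense. We write

$$\langle v\rangle=(1+|v|^2)^{1/2},\qquad \|f\|_{k,\alpha}=\sup_v\langle v\rangle^ke^{\alpha|v|^2}|f(v)|.$$

For a function $\phi$ of velocity, put $\overline\phi=\int\phi(v')\,d\sigma$ and $\Delta\phi=2\overline\phi-\phi-\phi_*$. Then

$$\int\phi\,Q(F)\,dv=\iint|g|(\overline\phi-\phi)FF_*=\frac12\iint|g|\,\Delta\phi\,FF_*.$$

We repeatedly use the following property of hard spheres:

> **(U)** We have $|v'-v|\le|g|$. Under $d\sigma$, the component $v_1'$ is uniformly distributed on the interval of length $|g|$ centred at $(v_1+v_{*1})/2$. This interval contains $v_1$.

Integration along characteristics gives Green's formula:

$$\frac d{dt}\iint\Phi F=\iint\big(F\,\mathcal T\Phi+\Phi\,Q(F)\big)+\sum_X\Big(\int_{\rm in}-\int_{\rm out}\Big)\Phi F\,d\Gamma.\tag{2.1}$$

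Since $F$ is bounded by a Gaussian, truncation extends (2.1) to the polynomially growing and logarithmically singular test functions used below.

**Lemma 1.** *Let $f\ge0$ be bounded by a Gaussian, and let $\alpha>0$.*

**(a)** $\|Q^+(f)\|_{5,\alpha}\le C_\alpha\|f\|_{4,\alpha}^2$.

**(b)** *The functions $\nu[f]$ and $Q^+(f)$ are continuous. If $0\le f_n\to f$ weak-$*$ in $L^\infty$ and $\|f_n\|_{4,\alpha}$ is bounded, then*
$$\|\nu[f_n]-\nu[f]\|_{-2,0}+\|Q^+(f_n)-Q^+(f)\|_{4,\alpha}\to0.$$

**(c)** $Q^+(f)(v)\le C\langle v\rangle^{1/4}\|f\|_\infty^{3/4}\big(\int\langle w\rangle^{1/5}f\,dw\big)^{5/4}$.

**(d)** *For $k\ge4$ and $|v|^2\ge k$, with $C$ independent of $k$,*
$$\langle v\rangle^kQ^+(f)(v)\le\|f\|_{k,0}\Big(\frac Ck|v|\int f+C_k|v|^2\int_{|w|\ge|v|/\sqrt k}\frac{f(w)}{|v-w|}\,dw\Big).$$

**(e)** *For every $u\in\mathbb R$,*
$$\int_{\{v_1=u\}}\langle v\rangle^{3/2}Q^+(f)\,dv_2\,dv_3\le2\iint\langle v\rangle^{3/2}\mathbf 1_{|v_1-u|\le|g|}\,ff_*.$$

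*Proof.* Carleman's representation reads

$$Q^+(f)(v)=\frac1\pi\iint f(v+p)f(v+p')\,\delta_0(p\cdot p')\,dp\,dp'=\frac1\pi\langle A_v,\mathcal RA_v\rangle_{L^2(\mathbb S^2)}.$$

Here $A_v(\omega)=\int_0^\infty f(v+r\omega)\,r\,dr$, and $\mathcal R$ integrates over the great circle orthogonal to $\omega$. By the Funk–Hecke formula, $\mathcal R$ acts on harmonics of degree $n$ as multiplication by $2\pi P_n(0)=O(n^{-1/2})$.

For $w=v+p$ and $w'=v+p'$ we have $|w|^2+|w'|^2=|v|^2+|w+w'-v|^2$. By symmetry,

$$Q^+(f)(v)\le\frac2\pi\int\frac{f(w)}{|v-w|}\int_{E_w\cap\{|w'|\ge|v|/\sqrt2\}}f(w')\,dw'\,dw,\qquad E_w=v+(w-v)^\perp.\tag{2.2}$$

(a) The integral of $e^{-\alpha|w+w'-v|^2}$ over $E_w$ is at most $\pi/\alpha$. Also $\int\langle w\rangle^{-4}|v-w|^{-1}dw\le C\langle v\rangle^{-1}$. Insert these bounds in (2.2).

(b) If $v_n\to v$, then $A_{v_n}[f_n]\to A_v[f]$ weakly in $L^2(\mathbb S^2)$. Since $\mathcal R$ is compact, $Q^+(f_n)(v_n)\to Q^+(f)(v)$. This gives continuity and locally uniform convergence, and (a) controls large $v$. The assertion for $\nu$ follows in the same way, using $\nu[f_n]\le C\langle v\rangle$.

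(c) The embedding $H^{1/4}(\mathbb S^2)\subset L^{8/3}$ gives $\langle A,\mathcal RA\rangle\le C\|A\|_{H^{-1/4}}^2\le C\|A\|_{L^{8/5}}^2$. Splitting the radial integral at the optimal radius gives

$$A_v(\omega)\le C\|f\|_\infty^{3/8}\Big(\int_0^\infty f(v+r\omega)\,r^{11/5}dr\Big)^{5/8}.$$

Raise this to the power $8/5$, integrate in $\omega$, and use $|v-w|\le\langle v\rangle\langle w\rangle$.

(d) The inner integral in (2.2) is always at most $C_k\|f\|_{k,0}|v|^{2-k}$. Suppose $|w|\le|v|/\sqrt k$. Then $|v-w|\ge|v|/2$, and the distance $h$ from $0$ to $E_w$ satisfies $h^2\ge|v|^2-|w|^2\ge(1-1/k)|v|^2$. Hence

$$\int_{E_w}|w'|^{-k}dw'=\frac{2\pi h^{2-k}}{k-2}\le\frac Ck|v|^{2-k}.$$

Finally, $\langle v\rangle^k\le2|v|^k$ when $|v|^2\ge k$.

(e) Test $Q^+$ against $\langle v\rangle^{3/2}\psi(v_1)$ with $\psi\ge0$. Use (U), the inequality $\langle v'\rangle^{3/2}\le\langle v\rangle^{3/2}+\langle v_*\rangle^{3/2}$, and symmetry. This proves (e) for almost every $u$, and both sides are continuous in $u$. ∎

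By (b), the triple $(\nu[F],Q^+(F),j[F])$ of a periodic solution is continuous.

## 3. Estimates by the wall flux

In Sections 3–5, $F$ is any periodic solution of mass $m$. Let $\Omega_T$ be one period of $\Omega$, and put

$$\rho=\int F\,dv,\qquad y(t,x)=\int_{a(t)}^x\rho\,dx',\qquad J=\int_0^T(j_a+j_b)\,dt.$$

The net mass flux through each wall vanishes. Hence $0\le y\le m$ and $\mathcal Ty=\int g_1F_*\,dv_*$.

For a weight $h(v,v_*)$, define

$$n_h(t)=\iiint h\,FF_*\,dv\,dv_*\,dx,\qquad N[h]=\int_0^Tn_h\,dt.$$

The entropy production over one period and the wall pressure are

$$D=\int_{\Omega_T}\iiint|g|(FF_*-F'F_*')\log\frac{FF_*}{F'F_*'},\qquad P_X=\int(v_1-\dot X)\,v_1F(t,X(t),v)\,dv.$$

It matters that the following bounds are proportional to $J$, because we do not yet have a lower bound on $J$.

**Lemma 2.** *We have $0<J\le C$, $\int_0^TP_a\,dt\ge cJ$, and*

$$\sum_X\int_0^T\!\!\int\langle v\rangle^2F\,d\Gamma\,dt+\int_{\Omega_T}\!\int|v_1|^3F+N[|g|^3]+D\le CJ.\tag{3.1}$$

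*Proof.* We always integrate (2.1) over one period.

*Energy and momentum.* The test function $\langle v\rangle^2$ shows that its total outgoing flux equals its total incoming flux. The latter is at most $CJ$ by (1.2). This bounds the first term of (3.1).

Since the net mass flux vanishes, $P_X=\int(v_1-\dot X)^2F\,dv\ge cj_X$. The test function $v_1$ gives $\int P_a=\int P_b$, so both are at least $cJ$. The test function $(x-a)v_1$ then gives

$$cJ\le\int_0^T(b-a)P_b\,dt=\int_{\Omega_T}\int(v_1-\dot a)v_1F.\tag{3.2}$$

*Third moments.* For a convex monotone function $\phi(v_1)$, set

$$B_\phi=3|g_1||\phi-\phi_*|+|g|\Delta\phi.$$

We claim that $B_\phi\ge0$. Let $u=(v_1+v_{*1})/2$ and $h(r)=\phi(u+r)+\phi(u-r)$. This function is convex and nondecreasing on $r\ge0$. By (U) and Jensen's inequality,

$$\Delta\phi\ge h(|g|/4)-h(|g_1|/2).$$

If $|g|\ge2|g_1|$, the right side is nonnegative. Otherwise we use $\Delta\phi\ge2\phi(u)-\phi-\phi_*\ge-|\phi-\phi_*|$. This proves the claim.

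Take $\phi_\pm=\max(\pm v_1,0)^2$ and $\Phi_\pm=e^{\pm(3y+x)}\phi_\pm$. Symmetrization in $v,v_*$ gives

$$\int\big(F\,\mathcal T\Phi_\pm+\Phi_\pm Q(F)\big)dv=e^{\pm(3y+x)}\Big(\int|v_1|\phi_\pm F+\frac12\iint B_{\phi_\pm}FF_*\Big).$$

Both terms are nonnegative. The exponential is bounded above and below, and the wall terms in (2.1) are at most $CJ$. Therefore

$$\int_{\Omega_T}\int|v_1|^3F+N[B_{\phi_+}+B_{\phi_-}]\le CJ.$$

Now $\Delta(v_1^2)=|g|^2/6-g_1^2/2$ and $\sum_\pm|\phi_\pm-\phi_{\pm*}|\ge g_1^2/2$. Consequently

$$B_{\phi_+}+B_{\phi_-}\ge\tfrac32|g_1|^3-\tfrac12g_1^2|g|+\tfrac16|g|^3\ge\tfrac17|g|^3.$$

This bounds the second and third terms of (3.1), and shows that $J>0$. Hölder's inequality in (3.2) gives $J\le C(J^{2/3}+J^{1/3})$. Hence $J\le C$.

*Entropy.* The $H$-theorem gives

$$\frac D4\le\sum_X\int_0^T\Big(\int_{\rm in}-\int_{\rm out}\Big)F\log F\,d\Gamma\,dt.$$

To justify it, apply the chain rule to $F_\epsilon=F+\epsilon e^{-|v|^2}$. Replacing $Q(F)$ by $Q(F_\epsilon)$ costs $O(\epsilon|\log\epsilon|)$, and Fatou's lemma applies.

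Write $\log F=\log(F/M_X)+\log M_X$. The first part contributes at most zero by Jensen's inequality (the Darrozès–Guiraud argument). The second contributes at most $CJ$, since $|\log M_X|\le C\langle v\rangle^2$. ∎

Next we count collisions. The interaction functional goes back to Bony and Cercignani [4, 5]. Its combination with entropy production to recover the full factor $|g|$ appears in Zhu [14, §3].

Let $0\le\chi(v,v_*)\le1$ be symmetric. For $0<r\le\infty$ let $\psi_r(x)=(1-|x|/r)_+$, and define

$$m_{\rm loc}=\sup_{t,x,v}\iint\psi_r(x-x_*)\,\chi(v,v_*)\,F(t,x_*,v_*)\,dv_*\,dx_*,$$

$$\mathcal A(t)=\int\mathbf 1_{(x-x_*)g_1<0}\,\psi_r(x-x_*)\,\chi\,F(t,x,v)F(t,x_*,v_*)\,dv\,dv_*\,dx\,dx_*.$$

Then $0\le\mathcal A\le m\,m_{\rm loc}$. Smooth the indicator, apply (2.1) to each factor, and use $g_1\partial_x\mathbf 1_{xg_1<0}=-|g_1|\delta_0(x)$. Dropping the outgoing fluxes, we obtain

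$$\mathcal A'+n_{|g_1|\chi}\le2m_{\rm loc}\big(\|Q(F)(t)\|_{L^1_{x,v}}+j_a+j_b\big)+\frac{2m}r\iint|v_1|F.\tag{3.3}$$

**Lemma 3.** *We have $N[|g|]+\|Q(F)\|_{L^1(\Omega_T\times\mathbb R^3)}\le CJ$. Moreover,*

$$N[|g|\mathbf 1_{|g_1|<\eta|g|}]=o(1)\quad\text{as }\eta\to0.\tag{3.4}$$

*Proof.* Write $N=N[|g|]$, $A=FF_*$ and $A'=F'F_*'$. For $0<\eta\le1/4$,

$$A\le\eta^{-1/2}A'+\frac4{|\log\eta|}(A-A')\log\frac A{A'}.$$

Integrate against $|g|\mathbf 1_{|g_1|<\eta|g|}$, and exchange pre- and post-collisional variables in the first term on the right. The set $\{|\sigma_1|<\eta\}$ has measure $\eta$, so

$$N[|g|\mathbf 1_{|g_1|<\eta|g|}]\le\sqrt\eta\,N+\frac{4D}{|\log\eta|}.\tag{3.5}$$

The inequality $4(\sqrt A-\sqrt{A'})^2\le(A-A')\log(A/A')$ and Cauchy–Schwarz give $\|Q(F)\|_{L^1}\le\sqrt{DN}$. Integrating (3.3) over a period, with $r=\infty$ and $\chi=1$, gives $N[|g_1|]\le2m(\sqrt{DN}+J)$. With (3.5) at $\eta=1/4$ this yields

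$$N\le8m(\sqrt{DN}+J)+\tfrac12N+CD.$$

Thus $N\le CJ$, and the other assertions follow. ∎

## 4. Damping and non-concentration

We do not yet have a pointwise lower bound on $\nu[F]$. However, the momentum supplied by one wall must cross every trajectory on its way to the other wall. The next lemma turns this into damping.

**Lemma 4.** *There are a number $\bar p\ge cJ$ and a periodic weight $Z(t,x,v)$, with $1\le Z\le C$, that have the following properties.*

*Along every characteristic segment in $\Omega$,*

$$\Lambda(s)\ge c\,\bar p\,s-C.\tag{4.1}$$

*For test functions $\Psi(t,x,v)\ge0$, with $V=\langle v\rangle+|g|$,*

$$\frac d{dt}\iint Z\Psi F+\bar p\iint\Psi F\le\iint ZF\,\mathcal T\Psi+Ce_\Psi(t),\tag{4.2}$$

*where*

$$e_\Psi=\iiint|g|\Big[(\overline\Psi-\Psi)_++\frac{|g|}V\,\overline\Psi\Big]FF_*+\sum_Xj_X\int_{\rm in}\Psi M_X\,d\Gamma.$$

*Proof.* Let $0\le\zeta\le1$ be smooth, equal to $1$ on $|v|\le1$ and zero on $|v|\ge2$. For $R\ge1$ put $\phi(v)=v_1\zeta(v/R)$. Then $|\phi-v_1|\le|v|^2/R$ and $|\Delta\phi|\le C|g|^2/R$. Define

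$$W(t,x,v)=\phi(v)\,y(t,x)-\int_{a(t)}^x\int\phi(w)F(t,x',w)\,dw\,dx'.$$

This function is $C^1$ in $(t,x)$. With $\Pi(t)=\int(v_1-\dot a)\,\phi\,F(t,a(t),v)\,dv$, the moment equations give

$$\mathcal TW=\int g_1(\phi-\phi_*)F_*\,dv_*-\Pi(t)-\int_a^x\int\phi\,Q(F).$$

Set $\kappa=|\phi-\phi_*|\le4R$ and $p=\Pi-CR^{-1}n_{|g|^3}$. Then

$$\mathcal TW\le\int|g|\kappa F_*\,dv_*-p(t).$$

By (3.1), $\int_0^T|p-P_a|\le CJ/R$. Fix $R$, depending only on the data, so large that the mean $\bar p$ of $p$ is at least $cJ$. We also have $\int_0^T|p|\le C$.

Put $Z=W+\int_0^t(p-\bar p)+C_1$, with $C_1$ chosen so that $4R\le Z\le C$. Then

$$\mathcal TZ\le-\bar p+\int|g|\kappa F_*\,dv_*\le-\bar p+4R\,\nu[F].\tag{4.3}$$

Integration along a segment proves (4.1).

If $|w-v|\le|g|$, then $|\phi(w)-\phi(v)|\le C|g|/V$. Indeed, both values vanish unless $|v|\le2R+|g|$. In that case $V\le C(1+|g|)$, and the difference is at most $C\min(1,|g|)$. Hence

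$$\kappa+|Z(v')-Z(v)|\le C|g|/V.$$

Apply (2.1) to $Z\Psi$, use the first inequality in (4.3), and drop the outgoing flux. The coefficient of $|g|FF_*$ is

$$\overline{Z\Psi}-Z\Psi+\kappa\Psi\le(Z-\kappa)(\overline\Psi-\Psi)+C\frac{|g|}V\,\overline\Psi.$$

Since $0\le Z-\kappa\le C$, this proves (4.2). ∎

A collision can increase a logarithmic weight only by a bounded amount on average. To make this precise, let $d(v)>0$ be 1-Lipschitz, let $u\in\mathbb R$, and put

$$\Psi=\log^+\frac{d(v)}{|v_1-u|},\qquad d^\sharp=\sup_{|w-v|\le|g|}d(w).$$

Then

$$\overline\Psi\le2d^\sharp/|g|,\qquad\overline\Psi-\Psi\le5.\tag{4.4}$$

The first bound follows from (U), because $\int_{\mathbb R}\log^+(r/|z|)\,dz=2r$. It implies the second when $|g|\ge d(v)$. When $|g|<d(v)$, put $z=v_1-u$ and $z'=v_1'-u$. Then

$$\Psi(v')-\Psi(v)\le\log2+\log^+|z/z'|.$$

If $|g|\le|z|/2$, the last term is at most $\log2$. Otherwise its mean is at most $2|z|/|g|\le4$. This proves (4.4).

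**Lemma 5.** *We have $J\ge c$ and*

$$\sup_{t,u}\iint\Big(\langle v\rangle+\log^+\frac1{|v_1-u|}\Big)F\,dv\,dx\le C.\tag{4.5}$$

*Moreover, as $\delta\to0$,*

$$N[|g|\mathbf 1_{|g|\le\delta}]+N[|g|\mathbf 1_{|v|+|g|\ge1/\delta}]=o(1).\tag{4.6}$$

*Proof.* Take $\Psi=\langle v\rangle$ or $\Psi=\log^+(1/|v_1-u|)$. The bracket in $e_\Psi$ is at most $2|g|$ in the first case, and at most $7$ in the second. Lemmas 2 and 3 give $\int_0^Te_\Psi\le CJ$.

The periodic function $\mathcal U=\iint Z\Psi F$ satisfies $\mathcal U'+cJ\,\mathcal U\le Ce_\Psi$. Integrate over a period and divide by $J$. This bounds the mean of $\mathcal U$ by $C$. Since $\max\mathcal U\le\min\mathcal U+C\int_0^Te_\Psi$, we obtain (4.5).

By (4.5), at every time at least half of the mass has $|v_1|\ge c$. The third-moment bound in (3.1) now gives $J\ge c$.

Integrate (3.3) over a period with $r=\infty$ and either

$$\chi=\mathbf 1_{|g_1|\le\delta}\qquad\text{or}\qquad\chi=\mathbf 1_{|v|,|v_*|\ge1/(3\delta)}.$$

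In both cases $m_{\rm loc}=o(1)$ by (4.5), so $N[|g_1|\chi]=o(1)$. Since $|g|\chi\le\eta^{-1}|g_1|\chi+|g|\mathbf 1_{|g_1|<\eta|g|}$, (3.4) gives $N[|g|\chi]=o(1)$.

The remaining collisions in (4.6) have $|g|\ge1/(3\delta)$. They contribute at most $9\delta^2N[|g|^3]$. ∎

We can now fix $\gamma>0$, depending only on the data, such that

$$\gamma Z\le\bar p,\qquad e^{-\Lambda(s)}\le Ce^{-\gamma s}.\tag{4.7}$$

Extend $F$ by zero outside $\overline\Omega$. Given any point $(t_0,x_0)\in\mathbb R^2$, write

$$s=t_0-t,\qquad\xi=x+sv_1-x_0.$$

Thus $|\xi|$ is the distance by which a free particle misses that point, and $\mathcal T\xi=0$. Put $d_\delta(v)=\delta+(|v|-1/\delta)_+$ and

$$K_\delta=\sup_{t_0,x_0}\int_0^\infty\frac{e^{-\gamma s}}s\iint\mathbf 1_{|\xi|<s\,d_\delta(v)}\,F(t_0-s,x,v)\,dv\,dx\,ds.$$

**Lemma 6.** *We have $K_\delta=o(1)$ as $\delta\to0$, and $K_\delta\le C\delta$ for $\delta\ge1$. Moreover,*

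$$\varepsilon(\ell):=\sup_{t_0}\int_{t_0-\ell}^{t_0}n_{|g|^{11/4}}\,dt=o(1)\quad\text{as }\ell\to0.\tag{4.8}$$

*Proof.* For $s>0$ take $\Psi=\log^+(s\,d_\delta(v)/|\xi|)$. It has the form used in (4.4), with $u=(x_0-x)/s$, and

$$\mathcal T\Psi=-s^{-1}\mathbf 1_{|\xi|<s\,d_\delta(v)}.$$

We always have $d_\delta^\sharp\le\delta+V$. If $|v|+|g|<1/\delta$, then $d_\delta^\sharp=\delta$. Splitting at $|v|=1/\delta$ and using the Gaussian decay of $M_X$ gives $\int_{\rm in}\Psi M_X\,d\Gamma\le C\delta$. Hence (4.4) yields

$$e_\Psi\le Cn_h+C\delta(j_a+j_b),\qquad h=\min(|g|,\delta)+\delta|g|+|g|\mathbf 1_{|v|+|g|\ge1/\delta}.$$

The function $\iint Z\Psi F$ is nonnegative, and it is bounded in time because $F$ is bounded by a Gaussian. Multiply (4.2) by $e^{-\gamma s}$ and integrate over $t<t_0$. By (4.7) and periodicity,

$$K_\delta\le C(N[h]+\delta).$$

Both assertions about $K_\delta$ now follow from Lemma 3, (4.6), and the inequality $\min(|g|,\delta)\le|g|\mathbf 1_{|g|\le\sqrt\delta}+\sqrt\delta\,|g|$.

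Next let $m_0=\int_{|x-x_0|\le r}\rho(t_0,x)\,dx$, with $r<1/e$. Let $A\ge1$ and $r\le s\le1$. Test the continuity equation with a function of $x$ that equals $1$ on $|x-x_0|\le As$, vanishes for $|x-x_0|\ge2As$, and has slope at most $1/(As)$. By (4.5), at time $t_0-s$ the set

$$\{|x-x_0|\le2As,\ |v|<A\}$$

has mass at least $m_0-C/A$. On this set $|\xi|<3As$. Hence

$$(m_0-C/A)\,|\log r|\le CK_{3A}\le CA.$$

The choice $A=|\log r|^{1/2}$ gives $m_0\le C|\log r|^{-1/2}$.

Finally, integrate (3.3) over $[t_0-\ell,t_0]$ with $\chi=1$ and $r=\sqrt\ell$. For small $\ell$ this gives

$$\int_{t_0-\ell}^{t_0}n_{|g_1|}\,dt\le C|\log\ell|^{-1/2}+C\sqrt\ell.$$

By (3.4), the corresponding integral of $n_{|g|}$ is $o(1)$. Hölder's inequality with $N[|g|^3]\le C$ proves (4.8). ∎

## 5. Pointwise bounds

### Upper bounds on density and flux

Following an idea of Biryuk, Craig and Panferov [3], we control the density together with its free evolution. Put

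$$\mathsf M=\sup_{t_0,\,x_0,\,s\ge0}e^{-\gamma s}\int\langle v\rangle^{3/2}F(t_0-s,x_0-sv_1,v)\,dv.$$

This number is finite and positive, and

$$\int\langle v\rangle^{3/2}F\,dv\le\mathsf M,\qquad e^{-\gamma s}\iint\mathbf 1_{|\xi|\le r}\langle v\rangle^{3/2}F(t_0-s,x,v)\,dv\,dx\le2r\mathsf M.\tag{5.1}$$

**Lemma 7.** $\mathsf M+\|j\|_\infty\le C$.

*Proof.* Set

$$I=\sup_{t_0,x_0}\int_0^\infty e^{-\gamma s}\int\langle v\rangle^{3/2}Q^+(F)(t_0-s,x_0-sv_1,v)\,dv\,ds.$$

By (1.3) and (4.7), $\mathsf M\le C\|j\|_\infty+CI$.

The second term of (1.3) contributes at most $CI$ to $j_X(t)$. For the first term, parametrize $v_1$ by the emission time $\tau<t$ on the wall $Y$:

$$v_1=u(\tau)=\frac{X(t)-Y(\tau)}{t-\tau},\qquad u'(\tau)=\frac{u-\dot Y(\tau)}{t-\tau}.$$

Let $E$ be the set of $\tau$ for which the open chord from $(\tau,Y(\tau))$ to $(t,X(t))$ lies in $\Omega$. The map $u$ is injective on $E$. By the area formula, the first term contributes $\sum_Y\int_{-\infty}^tG_{XY}(t,\tau)\,j_Y(\tau)\,d\tau$, where

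$$G_{XY}=\mathbf 1_E\,\frac{|u-\dot X(t)|\,|u-\dot Y(\tau)|}{t-\tau}\int_{\{v_1=u\}}e^{-\Lambda(t-\tau)}M_Y(\tau,v)\,dv_2\,dv_3.\tag{5.2}$$

If $X=Y$, then $|u-\dot X(t)|\le C(t-\tau)$. If $X\ne Y$, then $(t-\tau)^{-1}\le C(1+|u|)$. In both cases $G_{XY}\le Ce^{-\gamma(t-\tau)}$. Since $J\le C$, we conclude that

$$\mathsf M+\|j\|_\infty\le C+CI.\tag{5.3}$$

Use Lemma 1(e) and the substitution $x=x_0-su$. The integral defining $I$ is at most

$$2\int_0^\infty\frac{e^{-\gamma s}}s\iiint\langle v\rangle^{3/2}\mathbf 1_{|\xi|\le s|g|}\,FF_*\,dv\,dv_*\,dx\,ds,$$

with $F$ and $F_*$ evaluated at $(t_0-s,x)$. Fix $0<\delta\le1$ and $\ell,\vartheta>0$, and split the domain into four regions.

*Region 1: $|g|\le d_\delta(v)/2$.* Since $d_\delta\le\langle v\rangle$, we have $\langle v\rangle\le2\langle v_*\rangle$. Integrating in $v_*$ by (5.1) bounds the contribution by $C\mathsf MK_\delta$.

In the other three regions $|g|>d_\delta(v)/2$. Thus $|g|>\delta/2$ and $\langle v\rangle\le C_\delta|g|$.

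*Region 2: $s|g|^{5/4}\le\vartheta$.* Here $s\le C_\delta\vartheta$ and $|\xi|\le s(\vartheta/s)^{4/5}$. The two inequalities in (5.1) bound the contribution by

$$4\mathsf M^2\int_0^{C_\delta\vartheta}(\vartheta/s)^{4/5}ds\le C_\delta\,\vartheta\,\mathsf M^2.$$

*Region 3: $s|g|^{5/4}>\vartheta$ and $s\le\ell$.* Here $\langle v\rangle^{3/2}/s\le C_\delta|g|^{11/4}/\vartheta$. The contribution is at most $C_\delta\,\varepsilon(\ell)/\vartheta$.

*Region 4: $s>\ell$.* The contribution is at most $C_\delta N[|g|^3]/\ell$.

With $\vartheta=\sqrt{\varepsilon(\ell)}/\mathsf M$ we obtain

$$I\le\big(CK_\delta+C_\delta\sqrt{\varepsilon(\ell)}\big)\mathsf M+C_\delta/\ell.$$

By Lemma 6 we may choose first $\delta$ and then $\ell$, depending only on the data, so that the multiple of $\mathsf M$ is absorbed in (5.3). ∎

### Lower bounds

We now know that $\nu[F]\le C\langle v\rangle$. Let $V_0=1+\|\dot a\|_\infty+\|\dot b\|_\infty$.

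Fix a small $\tau_0>0$. If $X\ne Y$ and $\tau_0\le t-\tau\le2\tau_0$, the chord in (5.2) has slope $V_0\le|u|\le C$. It therefore lies in $\Omega$, and $G_{XY}\ge c$. Hence

$$j_X\ge c\,\mathbf 1_{[\tau_0,2\tau_0]}*j_Y.$$

If $n\tau_0>T$, the $n$-fold convolution of this indicator is bounded below on an interval of length $T$. Iterating $n$ and $n+1$ times gives $j_X\ge cJ\ge c$.

On a fixed unit ball contained in $\{v_1\ge V_0\}$ we have $\bar s\le C$. So (1.3) gives $F\ge c$ on that ball. Consequently

$$\rho\ge c,\qquad\nu[F]\ge c\langle v\rangle.\tag{5.4}$$

Formula (1.3) also gives $F>0$ whenever $\bar s<\infty$, in particular for $v_1\ne0$. It follows that $Q^+(F)>0$, and hence $F>0$, everywhere.

### The Gaussian bound

Let $\mathsf w(v)$ be a weight with $\mathsf w(v)\le\mathsf w(v')\,\mathsf w(v_*')$. Then $\mathsf wQ^+(F)\le Q^+(\mathsf wF)$. By (1.3) and (5.4),

$$\mathsf wF(t,x,v)\le C\sup(\mathsf wM_X)+C\langle v\rangle^{-1}\sup_{t,x}Q^+(\mathsf wF)(t,x,v).\tag{5.5}$$

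First take $\mathsf w=\langle v\rangle^{5/4}$. Since $5/4+1/5<3/2$, Lemmas 1(c) and 7 give $\|\mathsf wF\|_\infty\le C+C\|\mathsf wF\|_\infty^{3/4}$. Thus $\langle v\rangle^{5/4}F$ is bounded by $C$ in both $L^1_v$ and $L^\infty_v$.

Next let $k\ge7$, $L>0$ and $0\le\alpha\le\alpha_0:=1/(4\max\theta_X)$. Put

$$f=e^{\alpha\min(|v|^2,L)}F,\qquad S(\alpha)=\sup_{t,x}\|f\|_{k,0}.$$

The function $S$ is finite and continuous. Since $f\le F+\alpha|v|^2f\le F+\alpha S\langle v\rangle^{-5}$, we have

$$\int f\,dw+\int\frac{\langle w\rangle^{5/4}f(w)}{|v-w|}\,dw\le C(1+\alpha S),$$

with $C$ independent of $k$. Also $e^{\alpha\min(|v|^2,L)}Q^+(F)\le Q^+(f)$. Arguing as for (5.5) and using Lemma 1(d), we get, for $|v|^2\ge k$,

$$\langle v\rangle^kf\le C_k+\big(C/k+C_k|v|^{-1/4}\big)S(1+\alpha S).$$

Fix $k$, and then $R_1\ge\sqrt k$, so that the first bracket is at most $1/4$ for $|v|\ge R_1$. For $|v|\le R_1$ use the bound on $F$ already proved. This gives

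$$S\le C_2+\tfrac14S(1+\alpha S),$$

with $C_2$ independent of $\alpha$ and $L$.

Thus $S(0)<2C_2$, and the value $S(\alpha)=2C_2$ is impossible when $\alpha<1/(2C_2)$. By continuity, $S(\alpha)<2C_2$ at $\alpha=\min(\alpha_0,1/(4C_2))$. Letting $L\to\infty$, we obtain

$$\sup_{t,x}\|F\|_{4,\alpha}\le C.\tag{5.6}$$

This completes the proof of part 2 of the Theorem. ∎

## 6. Existence

### The fixed-point problem

Interpolate the wall data linearly in $\lambda\in[0,1]$, from $(a,b,U_X,\theta_X)=(0,1,0,1)$ at $\lambda=0$ to the given data at $\lambda=1$. The preceding estimates are uniform in $\lambda$. Fix a common $\alpha$ in (5.6), no larger than any of the values of $\alpha_0$. At $\lambda=0$ one solution is

$$\mu=m(2\pi)^{-3/2}e^{-|v|^2/2},\qquad\text{with flux }j_\mu=m/\sqrt{2\pi}.$$

Identify each domain, modulo the period, with $\mathcal C=(\mathbb R/T\mathbb Z)\times[0,1]$ through $x=a+z(b-a)$. Let $\mathcal Y$ be the Banach space of pairs $(\nu,q)$ of continuous functions of $v$, with norm $\|\nu\|_{-2,0}+\|q\|_{4,\alpha}$. Our unknown is

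$$\mathbf u=(\nu,q,j)\in\mathcal X=C(\mathcal C;\mathcal Y)\times C(\mathbb R/T\mathbb Z)^2,$$

where $\mathcal X$ carries the maximum norm. Write $\mathcal N(f)=(\nu[f],Q^+(f))$ and $\mathbf u_0=(1,\mu,j_\mu)$.

By Section 5 and Lemma 1(a), there are $R_0,j_0>0$ such that $\mathbf u_0$ and the triples of all solutions of mass $m$, for all $\lambda$, satisfy

$$\|\mathbf u\|<R_0,\qquad\min j>j_0.\tag{6.1}$$

Let $F_\lambda[\mathbf u]$ be given by (1.3). Suppose $\nu,q\ge0$, $\|\mathbf u\|\le R_0$ and $j\ge j_0$. The argument for (5.4) shows that $\nu[F_\lambda[\mathbf u]]\ge\nu_0$ for a fixed $\nu_0\in(0,1]$. Put

$$\mathcal K_0=\{\mathbf u:\nu\ge\nu_0,\ q\ge0\},\qquad\mathcal B=\{\mathbf u\in\mathcal K_0:\|\mathbf u\|\le R_0,\ j\ge j_0\}.$$

For $\mathbf u\in\mathcal B$, the function $F=F_\lambda[\mathbf u]$ satisfies $\|F\|_{4,\alpha}\le C$. Let $\bar m[F]$ be its time-averaged mass. Define a map $\mathcal S:\mathcal B\to\mathcal K_0$ by

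$$\mathcal S(\mathbf u)=\Big(\eta\,\mathcal N(F)+(1-\eta)(1,\mu),\ \ \eta'j[F]+(1-\eta')j_\mu+\eta\,(m-\bar m[F])\Big).$$

The parameters $(\lambda,\eta,\eta')$ run along the polygonal path

$$(0,0,0)\to(0,0,1)\to(0,1,1)\to(1,1,1).$$

At the start of the path, $\mathcal S\equiv\mathbf u_0$.

### Continuity

For fixed $\mathbf u\in\mathcal B$, we claim that

$$(\lambda,t,z)\mapsto F_\lambda[\mathbf u](t,z,\cdot)\in L^1_v\quad\text{is continuous.}\tag{6.2}$$

Fix a point $(t,x)$ and apply Sard's lemma to $\tau\mapsto(x-Y(\tau))/(t-\tau)$. It shows that for almost every $v_1$ the backward ray is nowhere tangent to a wall. For such $v_1\notin\{0,\dot a(t),\dot b(t)\}$, the exit time $\bar s$ is finite and continuous at the given $(\lambda,t,z)$. Dominated convergence in (1.3) proves (6.2).

Now let $\mathbf u,\tilde{\mathbf u}\in\mathcal B$, and put $\mathcal E(t,x)=\|(\nu,q)-(\tilde\nu,\tilde q)\|_{\mathcal Y}$. Subtracting the equations gives

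$$|F-\tilde F|\le Ce^{-\alpha|v|^2}\Big(\|j-\tilde j\|_\infty+\int_0^{\bar s}e^{-\nu_0s}\,\mathcal E(t-s,x-sv_1)\,ds\Big).$$

Integrate in $v$ and substitute $x'=sv_1$. The kernel $s^{-1}e^{-\nu_0s/2}e^{-\alpha x'^2/2s^2}$ belongs to $L^{3/2}(ds\,dx')$. Hölder's inequality therefore gives

$$\sup_{\lambda,t,z}\int\langle v\rangle|F-\tilde F|\,dv\le C\big(\|\mathcal E\|_{L^3(\mathcal C)}+\|j-\tilde j\|_\infty\big).\tag{6.3}$$

By (6.2), (6.3) and Lemma 1(b), $\mathcal S$ is well defined and jointly continuous in $\mathbf u$ and the parameters.

### Compactness

We use iterated convex hulls, as in Sadovskii's theory of limit-compact maps. Let $\mathcal K_{i+1}$ be the closed convex hull of the images of $\mathcal K_i\cap\mathcal B$ under all the maps $\mathcal S$ on the path. These sets decrease, and all contain $\mathbf u_0$. We show that $\mathcal K_3$ is compact. Closed convex hulls preserve relative compactness, so it suffices to examine the images.

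*Step 1. The $(\nu,q)$-components of $\mathcal K_1$ are relatively compact in $L^3(\mathcal C;\mathcal Y)$.*

We use the averaging lemma [12]: if $F_n$ and $\mathcal TF_n$ are bounded in $L^2_{\rm loc}$, then $\int\psi F_n\,dv$ is relatively compact in $L^2_{\rm loc}(dt\,dx)$ for each $\psi\in C_c(\mathbb R^3)$.

Let $F_n=F_{\lambda_n}[\mathbf u_n]$, where we may assume $\lambda_n\to\lambda$. The lemma applies in the interior of the limiting domain. The averages are bounded, so they are relatively compact in $L^2(\mathcal C)$. By a diagonal argument, along a subsequence $F_n(t,z,\cdot)$ converges weak-$*$ for almost every $(t,z)$. Lemma 1(b) and dominated convergence show that $\mathcal N(F_n)$ converges in $L^3(\mathcal C;\mathcal Y)$.

*Step 2. The $j$-components of $\mathcal K_2$ are relatively compact in the uniform norm.*

By Step 1 and (6.3), it suffices to fix $(\nu,q)$ and let $\lambda$ and $j$ vary. The contribution of $q$ to $j[F]$ is continuous in $(\lambda,t)$, as in (6.2). The contribution of $j$ has the kernel (5.2), now bounded by $Ce^{-\nu_0(t-\tau)}$.

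At each $(\lambda,t)$ this kernel is continuous in $(\lambda,t)$ for almost every $\tau$. Indeed, where $u'(\tau)=0$, the factor $|u-\dot Y(\tau)|$ vanishes. Among the other $\tau$, those whose chord is somewhere tangent to a wall form a null set, by Sard's lemma. For all remaining $\tau$, the indicator $\mathbf 1_E$ is locally constant.

Hence the kernel is a continuous function of $(\lambda,t)$ with values in $L^1(d\tau)$, and the Arzelà–Ascoli theorem applies. The additive constants $m-\bar m[F]$ are bounded.

*Step 3.* By Steps 1 and 2, $\mathcal K_2\cap\mathcal B$ is totally bounded for the norm on the right of (6.3). By (6.2) and (6.3), the corresponding functions $F$ form a relatively compact subset of $C(\mathcal C;L^1_v)$. They share a Gaussian bound, so Lemma 1(b) shows that $\mathcal K_3$ is compact in $\mathcal X$.

### Fixed points along the path

At a fixed point of $\mathcal S$, the function $F=F_\lambda[\mathbf u]$ solves

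$$\mathcal TF=\eta\,Q(F)+(1-\eta)(\mu-F).$$

If $\eta'=1$, the mass balance over one period reads

$$\big((1-\eta)+2\eta\big)\,T\,(m-\bar m[F])=0,$$

so $\bar m[F]=m$. If $\eta'<1$, then $\eta=0$. In either case $j=\eta'j[F]+(1-\eta')j_\mu$.

If $\eta=1$, then $F$ is a periodic solution of mass $m$, and (6.1) holds.

If $\eta<1$, then $\lambda=0$. Let $H(r)=r\log r-r+1$. The relative entropy balance and Jensen's inequality at the walls give

$$(1-\eta)\int_{\Omega_T}\int(F-\mu)\log\frac F\mu\le j_\mu\sum_X\int_0^T\Big[H\Big(\frac{j_X}{j_\mu}\Big)-H\Big(\frac{j_X[F]}{j_\mu}\Big)\Big]dt\le0.$$

The last inequality holds because $H$ is convex and nonnegative, with $H(1)=0$. Hence $F=\mu$. Then $\mathbf u$ is a convex combination of $\mathbf u_0$ and the triple of $\mu$, so (6.1) holds again.

### Conclusion

Let $\mathcal O$ be the set of $\mathbf u\in\mathcal K_3$ satisfying (6.1). It is relatively open in the compact convex set $\mathcal K_3$, and it contains $\mathbf u_0$.

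The maps $\mathcal S:\overline{\mathcal O}\to\mathcal K_3$ form a continuous homotopy. It has no fixed point on the relative boundary of $\mathcal O$, and it starts from the constant map $\mathbf u_0$. By the normalization and homotopy invariance of the fixed-point index [13], the final map has index one, and therefore has a fixed point. This fixed point gives a periodic solution of mass $m$ for the prescribed data, which proves part 1.

If the data are independent of time, all the maps preserve the closed subspace of time-independent triples. The same argument in that subspace proves part 3. ∎

## References

1. K. Aoki, S. Kosuge, T. Fujiwara, T. Goudon, *Unsteady motion of a slightly rarefied gas caused by a plate oscillating in its normal direction*, Phys. Rev. Fluids 2 (2017), 013402.
2. L. Arkeryd, A. Nouri, *$L^1$ solutions to the stationary Boltzmann equation in a slab*, Ann. Fac. Sci. Toulouse Math. 9 (2000), 375–413. See also Ann. Scuola Norm. Sup. Pisa 27 (1998), 533–556.
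3. A. Biryuk, W. Craig, V. Panferov, *Strong solutions of the Boltzmann equation in one spatial dimension*, C. R. Math. Acad. Sci. Paris 342 (2006), 843–848.
4. J.-M. Bony, *Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann en dimension 1 d'espace*, Journées Équations aux dérivées partielles (1987), Exp. XVI.
5. C. Cercignani, *A remarkable estimate for the solutions of the Boltzmann equation*, Appl. Math. Lett. 5 (1992), 59–62.
6. S. Chang, R. Duan, S. Liu, *On a free boundary problem of the Boltzmann equation*, arXiv:2607.24053.
7. Z. Chang, M. Zhong, *Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions*, arXiv:2611.08159.
8. R. Duan, J. Ni, *Three-dimensional time-periodic problem on the Boltzmann equation with external force*, arXiv:2604.21339.
9. R. Duan, Y. Wang, Z. Zhang, *The Boltzmann equation with time-periodic boundary temperature*, arXiv:1807.07267.
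10. R. Duan, Z. Zhang, *Solutions to a moving boundary problem on the Boltzmann equation*, arXiv:1812.04797.
11. R. Esposito, Y. Guo, C. Kim, R. Marra, *Non-isothermal boundary in the Boltzmann theory and Fourier law*, Comm. Math. Phys. 323 (2013), 177–239.
12. F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988), 110–125.
13. A. Granas, J. Dugundji, *Fixed Point Theory*, Springer, 2003.
14. Y. Zhu, *Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one*, arXiv:2612.02164.
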